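# Deterministic Dynamic Vertex Cover: Polylogarithmic Dependence on 1/ε, Exact Factor 2, and Constant Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhattacharya and Kulkarni maintain a (2+ε)-approximate minimum vertex cover deterministically in O(1/ε²) amortized update time. We reduce this to polylog(1/ε), still independent of the number n of vertices. This yields a deterministic *exact* 2-approximation in polylog(n) amortized time, where the best previous bound was n^{1/2+o(1)}. A second algorithm has O(1/ε) *worst-case* update time, where the best previous bound was O(ε⁻² log n). Both algorithms handle vertex costs.

## 1. Introduction

A simple graph on n ≥ 2 vertices starts with no edges and undergoes edge insertions and deletions. Vertex v has an integer cost $c_v\in[1,W]$, and W = 1 is the unweighted problem. We want to maintain explicitly a vertex cover whose cost is close to the minimum, OPT.

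We use a word RAM with $\Omega(\log(nW/\varepsilon))$-bit words. A deletion supplies a pointer to the edge. We allow $O(n\log^2(nW/\varepsilon))$ initial time to allocate empty tables.

### Previous results

**Amortized time.** Building on [BHI15], Bhattacharya and Kulkarni [BK19] obtained ratio 2+ε in $O(\varepsilon^{-2})$ time for unit costs. With costs, the set cover algorithms of [BHNW21, BSZ25] give $O(\varepsilon^{-3}+\varepsilon^{-2}\log W)$.

**Worst-case time.** After [BHN17, BHNW21], Solomon, Uzrad and Zhang [SUZ24] obtained ratio 2+ε in $O(\varepsilon^{-2}\log n)$ time, with costs.

**Ratio exactly 2.** The known algorithms maintain a maximal matching and assume unit costs. Solomon's randomized O(1) bound [Sol16] needs an oblivious adversary. Deterministically, [BBKS25] achieved $\tilde O(n^{8/9})$ amortized time, and Chuzhoy, Khanna and Song [CKS26] achieved $n^{1/2+o(1)}$.

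### New results

A *fractional matching* is a vector $y\ge 0$ on the edges such that every *slack* $s_v=c_v-\sum_{e\ni v}y_e$ is nonnegative. A vertex is *tight* if its slack is zero. The vector y is *maximal* if every edge has a tight endpoint. Put $Y=\sum_e y_e$. Weak duality gives $Y\le\mathrm{OPT}$. Throughout, 0 < ε < 1.

**Theorem 1.** A deterministic algorithm maintains a vertex cover C and a fractional matching with $c(C)\le(2+\varepsilon)Y$ in $O(\log^9(2/\varepsilon))$ amortized update time.

**Corollary 2.** A deterministic algorithm maintains a maximal fractional matching and a vertex cover of cost at most 2·OPT in $O(\log^9(nW))$ amortized update time.

**Theorem 3.** A deterministic algorithm maintains a vertex cover C and a fractional matching with $c(C)\le(2+\varepsilon)Y$ in $O(1/\varepsilon)$ worst-case update time. Each update changes O(1/ε) vertices of C.

The table compares these with the best deterministic bounds known to me.

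| Guarantee | Previous | This paper |
|---|---|---|
| 2+ε, amortized, unit costs | $O(\varepsilon^{-2})$ [BK19] | $O(\log^9(2/\varepsilon))$ |
| 2+ε, amortized, with costs | $O(\varepsilon^{-3}+\varepsilon^{-2}\log W)$ [BHNW21] | $O(\log^9(2/\varepsilon))$ |
| 2, amortized, unit costs | $n^{1/2+o(1)}$ [CKS26] | $O(\log^9 n)$ |
| 2+ε, worst case, with costs | $O(\varepsilon^{-2}\log n)$ [SUZ24] | $O(1/\varepsilon)$ |

For weighted set cover of frequency f, Paul and Solomon [PS26] list O(f)-approximation with constant worst-case recourse as open. Theorem 3 achieves it for vertex cover. We do not maintain an integral maximal matching, and we have not optimized the exponent 9.

### Ideas and credit

We use the primal-dual level framework of [BHI15] and edge ownership as in [BGS11]. From [BK19] we take the principle that an error becomes geometrically cheaper as it moves to heavier edges.

The bottleneck is a cover vertex that has a little slack and owns many edges to tight neighbours. Examining these edges is too expensive. Theorem 1 instead moves the slack along a short alternating walk to a vertex that can cheaply give its edges away (Section 3).

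Such walks make edge weights drift, and repairing the drift creates new slack. We control this feedback by pairing each increased edge with a decreased edge of almost the same weight (Section 4).

Theorem 3 is proved independently in Section 5. It uses constant-time repair steps, scheduled highest level first. A highest-priority scheduler and tail potentials also appear in [PS26], for greedy set cover.

Section 3 uses the logarithmic method of [BS80]. Switching along a two-edge path while keeping its middle vertex saturated also appears in [CKS26].

## 2. Common setup

Both algorithms maintain a fractional matching y, and make one endpoint of each edge its *owner*. The cover C is the set of vertices that own an edge. With $D=\sum_{v\in C}s_v$,

$$c(C)=\sum_{v\in C}\Big(s_v+\sum_{e\ni v}y_e\Big)\le 2Y+D.$$

So it suffices to show that **$D\le\varepsilon Y$ after every update**.

Higher levels will correspond to heavier edges. There are $O(\log(nW/\varepsilon))$ levels, so a set of levels fits in O(1) words and its maximum can be found in O(1) time [FW93].

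## 3. A routing structure

Fix an integer b ≥ 1, and put $\Delta=2^b$ and $h=b(b+2)$. Let H be an initially empty simple graph undergoing edge insertions and deletions. Each edge is inserted with one of J colours.

**Lemma 4.** There is a deterministic structure that maintains a set of *marked* edges of H and supports an operation Route(v). This operation removes no marks. It returns a walk

$$v=v_0,u_1,v_1,\dots,u_p,v_p=z,\qquad 0\le p\le h,$$

in which $v_{t-1}u_t$ and $u_tv_t$ are distinct edges of the same colour for every t. For any sequence of operations containing I insertions and R calls to Route, the following hold.

- **(a)** Between operations, at most $8|E(H)|/\Delta$ edges are marked.
- **(b)** The total time is $O(b^2(I+R))$, and marks are placed O(bI) times.
- **(c)** Suppose each edge gets an owner when inserted, and owners change only as follows: after a call to Route and before the next operation, z may hand edges it owns to their other endpoints. Then unmarked edges are handed over O(bI+bJR) times.

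**Proof.**

*Blocks.* A block is built on a set of edges and afterwards only loses edges. At construction, for each vertex u and each colour, split the block's edges of that colour at u into *groups* with *centre* u. These are *full* groups of exactly Δ edges and at most one smaller group. "Full" always refers to the size at construction. Each edge lies in two groups. The *members* of a group are the non-centre endpoints of its surviving edges.

Each vertex incident to the block at construction has a *rank* in {0,…,b}, initially 0. A vertex is *finished* in the block if it has rank b or had no edge in the block at construction.

For each $0\le r<b$, a group is either open or closed at r, and is initially open. It closes at r when its number of members of rank greater than r reaches $2^{b-r-1}$. It reopens at r when that number returns to zero.

To *traverse* the block, repeat the following until the current vertex is finished. Let r be its rank.

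- If it is a member of a group closed at r, walk through that group's centre to a member of rank greater than r.
- Otherwise *promote* it, increasing its rank by one.

The current rank increases in every iteration, so a traversal uses at most b pairs of edges. We also have the invariant

$$\text{each group has at most }2^{b-r}\text{ members of rank at least }r. \tag{1}$$

For r = 0 this is the size bound. For r > 0, the count grows only by a promotion made while the group is open at r−1, and before that promotion the count is below $2^{b-r}$.

*Cost of a block.* Each group keeps its members in lists by rank, together with the b counts used above. Each vertex keeps a list of the groups that contain it as a member and are closed at its current rank.

Suppose the block starts with k edges. Construction takes O(bk) time. A deletion updates O(b) counts. A promotion scans the edges of its vertex, and each vertex is promoted at most b times.

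By (1), closing or reopening a group at r updates the lists of at most $2^{b-r}$ members. Since the count was last zero, each closing is preceded by at least $2^{b-r-1}$ promotions of members from r to r+1. These pay for the closing and the next reopening.

A member of higher rank is found by scanning the rank lists upwards, in time proportional to the rank gained. Hence the block costs O(bk) in total, plus O(b) per traversal.

*Insertions.* We work in phases. A phase starting with m edges discards the old structure and builds one initial block on all edges. It lasts $\max(1,\lceil m/2\rceil)$ updates, the last of which starts the next phase.

Inserted edges wait in a buffer. Whenever the buffer has received $g=\max(1,\lceil m/\Delta\rceil)$ insertions, let j ≥ 0 be least such that no block has *order* j. (The initial block has no order.) Replace the buffer and the blocks of orders 0,…,j−1 by a new block of order j on their surviving edges.

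This happens at most Δ times per phase, so at most b+2 blocks exist at once. A block is destroyed only together with all younger blocks.

An inserted edge takes part in at most b+1 constructions during its phase. The size of an initial block is at most three times the length of the previous phase. There are at most 2I updates, so the total size of all blocks ever built is O(bI).

*Route.* Traverse all blocks from oldest to youngest, starting each traversal where the previous one ended. This gives p ≤ h and the time bound in (b).

We claim that during the traversal of a block, the current vertex is finished in all older blocks. Use induction over time. The claim holds on entering a block, by the previous traversal. A move within the block leads to a vertex of positive rank. That vertex was once the current vertex in this block, so it was then finished in all older blocks. Those blocks still exist, and it is still finished in them. This proves the claim. In particular, **z is finished in every block**.

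*Marks.* An edge of a block is *stuck* if both endpoints are finished in that block. By (1), a group contains at most one stuck edge. Mark the buffer edges and the stuck edges that lie in a full group. Newly stuck edges are detected during promotions.

An edge is marked at most once on insertion and once per block containing it. This completes (b).

During a phase that started with m edges, $|E(H)|\ge m/2$. The buffer holds at most $g-1\le m/\Delta$ edges. The current blocks were built on at most 3m/2 edges in total, so they have at most 3m/Δ full groups. Thus at most 4m/Δ edges are marked, proving (a).

For (c), note that every unmarked edge lies in a block. There are O(bI) handovers that are the first for their edge during the life of its block. At any later handover, both endpoints have been returned by Route during the block's life, so the edge is stuck. An unmarked stuck edge at z lies in a non-full group with centre z. There are at most J(b+2) such groups, each with at most one stuck edge. This proves (c). ∎

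## 4. Proof of Theorem 1

### 4.1 The algorithm

Let $b=\lceil\log_2(5/\varepsilon)\rceil$, with Δ and h as above. Let γ ≤ 1/2 be a small positive absolute constant, fixed in Lemma 6. Let η be the largest power of two at most γ/h. Let κ be the largest power of two at most γη/(bh). Then $\eta=\Theta(b^{-2})$ and $\kappa=\Theta(b^{-5})$.

**Levels.** Each vertex has an integer level ℓ(v). Initially it is L, the least integer with $2^L>\Delta W$. An edge e = uv has *level* and *ratio*

$$\ell(e)=\min(\ell(u),\ell(v)),\qquad \rho_e=y_e/2^{\ell(e)}.$$

Its owner is always an endpoint of level ℓ(e). An edge is *raisable* if its ratio is below 16. A *donor* of u is an edge at u of level ℓ(u) with ratio above 6.

Two operations change levels without changing weights.

- **Descend(u)** is used only when u has no donor. It decreases ℓ(u) by one. Vertex u becomes the owner of all edges whose level falls.
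- **Ascend(z)** is used only when z owns no raisable edge. First, z hands over each owned edge whose other endpoint has level ℓ(z). Then ℓ(z) increases by one.

**Routers.** For each level i, keep the edges of level i in a copy $H_i$ of the structure of Lemma 4. Edges enter and leave these copies only when we *synchronize*.

Synchronization treats every edge that has been inserted, been deleted or changed level since the previous synchronization. It also treats every edge whose ratio differs from its colour by more than η. Such an edge is removed from its router, if it is in one. If it still exists, it is inserted into $H_{\ell(e)}$, and its colour is a multiple of η nearest to $\rho_e$. Ratios will be bounded, so $J=O(1/\eta)$.

Let $d_v$ be the number of marked edges at v in $H_{\ell(v)}$. Define

$$x_v=s_v/2^{\ell(v)},\qquad \xi_v=\max(0,\,x_v-\kappa d_v).$$

A vertex v is *active* if $\xi_v\ge1/\Delta$.

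**Updates.** **Delete(e)** removes e. **Insert($u_1u_2$)** runs the following loop for $u=u_1$ and then for $u=u_2$:

> While $x_u<8$: if u has a donor, decrease its weight by $2^{\ell(u)}$; otherwise call Descend(u).

It then adds the edge with ratio 8, owned by an endpoint of minimum level.

To process an update, apply Insert or Delete, synchronize, and run rounds until no vertex is active.

**A round** has three parts.

1. **Shift.** Choose an active v. Put $i=\ell(v)$ and $\mu=\min(\xi_v,\kappa)$. Call Route(v) in $H_i$. For t = 1,…,p, move weight $\mu2^i$ from $u_tv_t$ to $v_{t-1}u_t$. This moves slack $\mu2^i$ from v to z. Note that ℓ(z) ≥ i.

2. **Drain.** Do this part only if ℓ(z) = i and now $\xi_z>0$. While $s_z>0$ and z owns a raisable edge e = zu, do the following.
   - Set $q=\min(s_z,\kappa2^i)$.
   - If ℓ(u) > i, add $a=\min(q,s_u)$ to $y_e$ and subtract a from q. If q is now zero, end this iteration.
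   - While ℓ(u) > i and u has no donor, call Descend(u). Vertex u is tight during these calls.
   - If ℓ(u) = i, hand e to u. Otherwise move weight q from a donor of u to e.

   If $s_z>0$ when the loop ends, call Ascend(z).

3. **Reset.** While some edge has ratio outside [4,18], *reset* it by Delete followed by Insert. Then synchronize.

### 4.2 Basic properties

Every operation keeps all slacks nonnegative and keeps each owner at the level of its edge.

**Lemma 5.** Ratios always lie in [3.5,19], and they lie in [4,18] at every synchronization. An edge that changes level gets a ratio in [7,12]. Only a shift can increase the distance of a ratio from [5,17].

**Proof.** Use induction over the operations. A shift starts with ratios in [4,18] and changes each by at most $h\kappa\le\eta\le1/2$. Every other weight change adds at most 1 to a ratio below 16, or subtracts at most 1 from a ratio above 6. Descend doubles ratios in [3.5,6]. Ascend halves ratios in [16,19]. New edges have ratio 8. None of these other operations increases the distance from [5,17]. In particular, each reset reduces the number of ratios outside [4,18]. ∎

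*Insert.* A Descend(u) that changes the level of some edge leaves u with a donor. Using a donor adds 1 to $x_u$, and descending doubles $x_u$. Also, u has positive slack or an incident edge. So the loop terminates and uses donors at most eight times. If it runs at all, it ends with $x_u<16$.

*Drain.* Each iteration hands over an edge, reduces $s_z$ by $\kappa2^i$, or makes z tight. Hence every round terminates.

*Number ranges.* A vertex ascends from level i only in a round begun by an active vertex of level i. Then $2^i\le\Delta W$, so no level exceeds L. In Insert, a vertex u descends from level j only if $1\le c_u<(8+19n)2^j$. A drain creates no new minimum level. So all levels are at least $\ell_0=\lfloor\log_2(1/(54n))\rfloor$. By induction, all weights and slacks are integer multiples of $\kappa2^{\ell_0}$, and they fit in O(1) words.

*Approximation.* Suppose an update has been fully processed, and let $m_i$ be the number of edges of level i. Every vertex has $s_v<2^{\ell(v)}(\kappa d_v+1/\Delta)$. At most $m_i$ owners have level i. By Lemma 4(a), their values $d_v$ sum to at most $16m_i/\Delta$. All ratios are at least 4, so

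$$D\le\frac{17}{\Delta}\sum_i2^im_i\le\frac{17}{4\Delta}Y\le\varepsilon Y. \tag{2}$$

### 4.3 Counting the operations

Each round has one of three types, determined just after its shift.

- **Type A:** ℓ(z) > i.
- **Type B:** ℓ(z) = i and $\xi_z=0$.
- **Type C:** the round has a drain.

Define its *volume* ν to be μ for types A and B. For type C, let ν be the value of $x_z$ at the start of the drain. In all cases ν ≥ μ.

Consider any finite prefix of the execution that ends with a synchronization. Let it contain T input updates, R rounds of total volume M, Q resets, and I insertions into routers. Sums over vertices below range over the at most 2T endpoints of the input updates. No other vertex ever changes.

**Lemma 6.** If γ is small enough, then M = O(T), Q = O(T) and $I=O(b^4T)$. Edges change level $O(b^2T)$ times.

**Proof.** We derive three inequalities. Their hidden constants do not depend on γ.

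*Resets.* Let $\psi(\rho)=\operatorname{dist}(\rho,[5,17])^2$ and $\Psi=\sum_e\psi(\rho_e)$. Initially Ψ = 0. By Lemma 5, only shifts increase Ψ. Each reset decreases it by more than 1.

Throughout a shift, each ratio is within $\eta+h\kappa\le2\eta$ of its colour. The two edges of a pair have the same colour, and ψ′ is 2-Lipschitz. So a pair with ratios ρ and ρ̃ changes Ψ by

$$\int_0^\mu\big(\psi'(\rho+a)-\psi'(\tilde\rho-a)\big)\,da\le8\eta\mu.$$

A shift has at most h pairs. Therefore

$$Q\le8h\eta M\le8\gamma M. \tag{3}$$

*Router insertions.* Let X be the total absolute change of ratios caused by changing the weights of existing edges. A shift contributes at most 2hμ, a drain at most 2ν, and an Insert at most 16. By (3), X = O(T+hM).

After its insertion or a level change, an edge has ratio in [7,12]. Its next level change requires ratio at most 6 or at least 16. So edges change level at most X times.

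An edge enters a router with its ratio within η/2 of its colour. So there are at most 2X/η reinsertions due only to colour. Thus

$$I\le T+Q+X+2X/\eta=O\big((T+hM)/\eta\big). \tag{4}$$

*Volume.* Let $\Phi=\sum_v(2x_v+\xi_v)$, which is initially O(T). An Insert or Delete increases the terms of O(1) vertices, each by O(1). For Insert, this follows from Section 4.2, because the far endpoint of a donor of u has level at least ℓ(u). Placing a mark does not increase Φ. Removing one increases it by at most 2κ, and this happens O(bI) times.

We claim that the shift and drain of a round together decrease Φ by at least ν/2. View the shift as three actions: remove slack $\mu2^i$ from v, place the new marks, and deposit the slack at z. The removal decreases Φ by 3μ, since $\mu\le\xi_v$.

- In type A, the deposit adds at most 3μ/2.
- In type B, it adds 2μ.
- In type C, it adds at most 3μ, and afterwards the term of z is at least 2ν.

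This proves the claim for types A and B. In type C, the drain removes all slack of z from level i. Each portion of that slack disappears, moves to the far endpoint of a donor, or stays at z as z ascends. In the last two cases it arrives at a level at least i+1, so these portions add at most 3ν/2 in total. A descending vertex is tight and contributes zero. Hence the drain decreases Φ by at least ν/2, proving the claim.

Since Φ ≥ 0, we obtain

$$M=O(T+Q+\kappa bI). \tag{5}$$

Substitute (3) and (4) into (5), using $\kappa b/\eta\le\gamma/h$. This gives $M\le K(T+\gamma M)$ for an absolute constant K. Fix γ ≤ 1/(2K). Then M = O(T), and the other bounds follow. ∎

A round can have very small volume, so we need a second potential to count rounds.

**Lemma 7.** $R=O(b^6T)$.

**Proof.** Call a round *large* if ν ≥ κ and *small* otherwise. There are at most $M/\kappa=O(b^5T)$ large rounds. Define

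$$\lambda(a)=\log_2\big(1+\Delta\min(a,1)\big),\qquad \Lambda=\sum_v\lambda(\xi_v).$$

The function λ is nondecreasing, concave and at most b+1. It is subadditive because λ(0) = 0. Moreover,

$$\lambda(a)-\lambda(a/2)\ge\log_2(4/3)\qquad\text{for }1/\Delta\le a\le1. \tag{6}$$

Initially Λ = O(T). An Insert, a Delete or a mark removal increases O(1) terms of Λ. The shift and drain of a large round increase O(ν/κ) terms. Together these increase Λ by

$$O\big(b(T+Q+bI+M/\kappa)\big)=O(b^6T).$$

Now consider the shift and drain of a small round. Here $\mu=\xi_v\in[1/\Delta,\kappa)$, so removing the slack from v decreases Λ by λ(μ). The deposit adds at most λ(μ/2) in type A, nothing in type B, and at most λ(μ) in type C.

In type C we have $\kappa d_z<\nu<\kappa$. Hence $d_z=0$ and $\xi_z=\nu\in[1/\Delta,1]$. Every iteration of the drain has $q=s_z$, so the first use of a donor ends the drain with z tight. Thus at most one vertex receives slack at a higher level: the far endpoint of that donor, or z itself if it ascends. The drain therefore removes λ(ν) from Λ and adds at most λ(ν/2).

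By (6), the shift and drain of every small round decrease Λ by at least $\log_2(4/3)$. Since Λ ≥ 0, the lemma follows. ∎

The bound holds for every finite prefix, so the processing of each update terminates.

### 4.4 Running time

For each vertex and level, keep the incident edges in two lists, according to whether their ratio exceeds 6. Also keep the number of marked incident edges in that level's router. For each vertex, keep its raisable and non-raisable owned edges, and the set of levels of its incident edges. Keep lists of the active vertices, the owners, and the edges touched since the last synchronization. Only touched edges need inspection during resets and synchronization. A change to one edge costs O(1) time.

A run of Descend(u) calls that change no edge is done in one O(1)-time jump. The jump stops at the highest level of an edge at u, or earlier if the enclosing loop ends. That loop ends at level i in a drain, and at level $\lfloor\log_2(s_u/8)\rfloor$ in Insert (read as −∞ if $s_u=0$). Every other Descend or Ascend costs O(1), plus O(1) per edge that changes level or is handed over.

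It remains to count handovers. They are made only by z, on edges of $H_i$, between Route and the next synchronization. An edge whose owner changes through Descend is removed from its router at the next synchronization, and is not handed over in the meantime. So Lemma 4(c) applies, and unmarked edges are handed over $O(bI+bJR)=O(b^9T)$ times. A drain hands over at most $d_z<\nu/\kappa$ marked edges, for a total of $O(b^5T)$.

There are at most M/κ+R drain iterations without a handover. Routers and shifts take $O(b^2(I+R))=O(b^8T)$ time. Lemma 6 bounds the resets and level changes. The total time is $O(b^9T)$. With (2), this proves Theorem 1. ∎

**Proof of Corollary 2.** Take $\varepsilon=(nW)^{-K'}$ for a large absolute constant K′. By (2), $D\le\varepsilon Y\le(nW)^{1-K'}$. On the other hand, D is an integer multiple of $\kappa2^{\ell_0}=\Omega(1/(nb^5))$, where $b=O(K'\log(nW))$. For K′ large enough this forces D = 0. Then every owner is tight, y is maximal, and $c(C)\le2Y\le2\,\mathrm{OPT}$. ∎

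## 5. Proof of Theorem 3

This section uses only the setup of Sections 1 and 2. Other symbols are defined afresh. Let θ be the largest power of two at most ε/80, and let S = 124/θ.

### 5.1 The algorithm

The *class* of an edge is $k(e)=\lfloor\log_2y_e\rfloor$. A *top edge* of u is an incident edge of maximum class. Each v ∈ C has an integer level ℓ(v). A vertex has level ∞ whenever it owns no edge. We maintain

$$k(e)\ge\ell(v)\ \text{ if }v\text{ owns }e,\qquad k(e)\le\ell(v)+1\ \text{ if }v\in e. \tag{7}$$

To *assign* e to u means to make u its owner and set $\ell(u)\leftarrow\min(\ell(u),k(e))$.

For v ∈ C, let $d_v$ be the number of edges of class exactly ℓ(v) that v owns. Let $x_v=s_v/(\theta2^{\ell(v)})$. Call v *active* if $x_v\ge d_v+1$.

**Deleting e.** Remove the edge.

**Inserting e.** For each endpoint u, compute the following in the old graph. Let $g_u$ be a top edge of u and put $\tau_u=2^{k(g_u)-1}$. If u is isolated, put $\tau_u=0$. Let

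$$\beta_u=\min\big(\max(s_u,\tau_u),\,2^{\ell(u)+1}\big)>0.$$

Let $y_e$ be the smaller of the two values $\beta_u$. For each endpoint whose old slack satisfies $s_u<y_e$, subtract $y_e-s_u$ from the weight of $g_u$ and assign $g_u$ to u. Add e and assign it to an endpoint with $\beta_u=y_e$.

**A step.** Choose an active vertex v of maximum level i. We call i the level of the step. If $d_v=0$, increase ℓ(v) by one; this is an *ascent*.

Otherwise let e = vu be an edge of class i owned by v, and put $q=\theta2^i\le s_v$. Apply the first rule that fits.

1. If ℓ(u) < i, assign e to u.
2. If $s_u\ge q$, add q to $y_e$.
3. If a top edge g = uw of u has class at least i+2, subtract $q-s_u$ from $y_g$, add q to $y_e$, and assign g to u.
4. Otherwise add $s_u$ to $y_e$ and assign e to u.

After each insertion or deletion, perform S steps, stopping early only if no vertex is active.

An *event* is one insertion, one deletion or one step. The first two kinds are *update events*.

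### 5.2 Invariants and time

All slacks stay nonnegative by construction. We check (7).

An edge whose weight decreases loses at most one class and is immediately assigned. For an insertion, this holds because $s_u<y_e$ implies $y_e\le\tau_u$. An edge that is new or whose weight increases has class at most one more than the old level of either endpoint.

Whenever an edge is assigned to u, one of the following holds.

- **(α)** Its class is ℓ(u)+1, so ℓ(u) and $d_u$ do not change. This covers rule 1 and a new edge with $y_e=2^{\ell(u)+1}$.
- **(β)** At the end of the event, u is tight and the edge's class is at least the maximum class at u minus one. This covers rules 3 and 4, the edges $g_u$, and a new edge with $y_e=\max(s_u,\tau_u)$.

For (β) in an insertion, note that $g_u$ is not incident to the other endpoint of e, because the graph is simple. An ascent requires $d_v=0$, so it also preserves (7). Thus (7) always holds.

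A level decreases only in case (β), and then $1\le c_u<n2^{\ell(u)+2}$. Also $2^{\ell(v)}\le W$ for v ∈ C. So all finite levels and all classes lie in $[j_0,j_1]$, where

$$j_0=\lfloor\log_2(1/(4n))\rfloor,\qquad j_1=\lfloor\log_2W\rfloor.$$

All weights are integer multiples of $\theta2^{j_0}$.

For each vertex and class, keep lists and counts of the incident edges and of the owned edges. For each level, keep a list of its active vertices. Record the nonempty lists in bit vectors. An event touches O(1) edges and vertices, so it takes O(1) time and changes O(1) vertices of C. This proves the time and recourse bounds.

It remains to bound D, although active vertices may remain after an update.

### 5.3 The effect of one event

For v ∈ C put $\phi_v=2x_v+\min(x_v,d_v)$. Define

$$\Phi_j=\sum_{v\in C:\ \ell(v)\ge j}\phi_v,\qquad D_j=\sum_{v\in C:\ \ell(v)\le j}s_v,\qquad N_j=|\{e:k(e)\ge j\}|.$$

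**Lemma 8.** For every j, the following hold.

- **(a)** An update event increases $\Phi_j$ by at most 24/θ, increases $D_j$ by at most $8\cdot2^j$, and decreases $N_j$ by at most 2.
- **(b)** No step increases $D_j$.
- **(c)** A step of level at least j decreases $\Phi_j$ by at least 1/2 and does not decrease $N_j$.
- **(d)** A step of level below j decreases $N_j$ by at most 1. If it is an ascent of v to level j, it increases $\Phi_j$ by at most $2s_v/(\theta2^j)+N_j$. Otherwise it increases $\Phi_j$ by at most 3/2.
- **(e)** If no vertex of level at least j is active, then $\sum_{v\in C:\,\ell(v)\ge j}x_v\le2N_j$ and $\Phi_j\le5N_j$.

**Proof.** By (α) and (β), a vertex that is assigned an edge does not increase its contribution to $\Phi_j$ or $D_j$. Losing ownership does not increase a contribution either. Only slack increases and ascents can do so.

(a) An update event causes at most two slack increases. By (7), an increase at w ∈ C is at most $2^{\ell(w)+2}$, so it adds at most 12/θ to $\phi_w$. At most two edges are removed or lose weight.

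(b) An ascent cannot increase $D_j$. The only slack increase in a step is at w in rule 3. There w gains at most q, while v loses q. By (7), ℓ(w) ≥ i+1. So w is counted in $D_j$ only if v is.

(c) An ascent changes $\phi_v$ from $2x_v$ to at most $3x_v/2$, where the old value $x_v$ is at least 1.

In rules 1 and 4, $d_v$ falls by one or v leaves C. Since $x_v\ge d_v$ beforehand, the contribution of v falls by at least 1.

In rules 2 and 3, $x_v$ falls by 1, so $\phi_v$ falls by at least 2. In rule 3, the contribution of w rises by at most $3q/(\theta2^{i+1})=3/2$.

Only g in rule 3 loses weight, and its class remains at least i+1. So $N_j$ does not decrease.

(d) The same calculations apply. A vertex ascending to level j brings its term $\phi_v\le2s_v/(\theta2^j)+d_v$ into $\Phi_j$, and $d_v\le N_j$.

(e) An inactive v ∈ C has $x_v<d_v+1$, which is at most twice the number of edges it owns. If ℓ(v) ≥ j, all those edges are counted by $N_j$. Summing gives the first bound. Adding $\sum d_v\le N_j$ gives the second. ∎

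### 5.4 The approximation ratio

Number the states between events 0,1,2,…. Fix the state t at the end of the processing of some update, and let Y and D refer to that state.

For $j_0\le j\le j_1+1$, let $t_j$ be the last state up to t with no active vertex of level at least j. Then

$$t_{j_0}\le\dots\le t_{j_1}\le t_{j_1+1}=t.$$

For $j_0\le j\le j_1$, let $a_j$ and $p_j$ be the numbers of update events and of steps between states $t_j$ and $t_{j+1}$. Write $a_{\ge j}$ and $p_{\ge j}$ for their suffix sums. Put

$$B_j=2N_j(t)+2a_{\ge j},\qquad A=\sum_j2^ja_j,\qquad P=\sum_j2^jp_j,\qquad B=\sum_j2^jB_j.$$

By the priority rule, every step after $t_j$ has level at least j, except possibly the very first event after $t_j$. Lemma 8 therefore gives $N_j(t_j)\le N_j(t)+2a_{\ge j}+1$. If $t_j<t$, some vertex of level at least j is active at t, so $N_j(t)\ge1$. Consequently

$$N_j(t_j)\le B_j\ \text{ always},\qquad B_j\ge2\ \text{ if }t_j<t. \tag{8}$$

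Summing geometric series gives $\sum_j2^jN_j(t)\le2Y$ and $\sum_j2^ja_{\ge j}\le2A$. Hence

$$B\le4Y+4A. \tag{9}$$

**There were many steps per update.** Every state in $(t_j,t]$ has an active vertex. So each update event after $t_j$ is followed by a full S steps, which gives $Sa_{\ge j}\le p_{\ge j}$. Multiplying by $2^j$ and summing,

$$SA\le2P. \tag{10}$$

**The potential limits the number of steps.** Suppose $t_j<t$ and the first event after $t_j$ is an ascent from level j−1 to level j. In that case let $F_j$ be the slack of the ascending vertex. Otherwise let $F_j=0$. Note that $F_{j_0}=F_{j_1+1}=0$.

By Lemma 8(e) and (8), $\Phi_j(t_j)\le5B_j$. Between $t_j$ and $t_{j+1}$, each update event adds at most 24/θ to $\Phi_j$. Each step subtracts at least 1/2, except possibly the first event. By Lemma 8(d) and (8), that exception requires a correction of at most $2B_j+2F_j/(\theta2^j)$.

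On the other hand, $\Phi_j(t_{j+1})\ge2F_{j+1}/(\theta2^j)$. Indeed, the vertex defining $F_{j+1}$, if there is one, has level j in state $t_{j+1}$. Combining these bounds,

$$\frac{p_j}{2}\le7B_j+\frac{24a_j}{\theta}+\frac{2(F_j-F_{j+1})}{\theta2^j}.$$

Multiply by $2^j$ and sum over j. The F terms telescope to zero, leaving

$$P/2\le7B+24A/\theta.$$

With (10), this gives $SA\le28B+96A/\theta$. Since S = 124/θ, we get $A\le\theta B$. Then (9) and θ ≤ 1/8 give $B\le8Y$.

**The total slack is small.** By Lemma 8(a), (b) and (e), together with (8),

$$D_j(t_{j+1})\le D_j(t_j)+8\cdot2^ja_j\le D_{j-1}(t_j)+2\theta2^jB_j+8\cdot2^ja_j.$$

Chain these inequalities from $j_0$ to $j_1$, using $D_{j_0-1}=0$ and $D_{j_1}(t)=D$. We obtain

$$D\le2\theta B+8A\le10\theta B\le80\theta Y\le\varepsilon Y.$$

This proves Theorem 3. ∎
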